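\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\leray}{\mathcal{L}}
\newcommand{\num}{\mathcal{N}}
\newcommand{\typ}{\mathcal{X}_N}
\newcommand{\win}{\mathcal{W}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Equilibria of random systems]
{On the number of equilibria of random neural networks and
Lotka--Volterra systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

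\maketitle

\begin{abstract}
We study the number of solutions of $x=b+J\phi(x)$ in $\R^N$, where
$\phi$ acts coordinatewise and the matrix $J$ has independent Gaussian
entries. This equation governs the equilibria of random neural networks
and of random Lotka--Volterra systems. It has been predicted that the
equilibria are exponentially numerous once the mean-field solution is
unstable. We prove that this holds with probability tending to $1$, and
we find the exact exponential rate for the equilibria that follow the
mean-field law. In particular, the network of Sompolinsky, Crisanti and
Sommers typically has one equilibrium for $g<1$ and exponentially many
for every $g>1$.

The equilibria are counted through their Leray measure. Its expected
value has a finite limit. We determine its correlation for two correlated
matrices, and derive a zero-one law from the analyticity of the answer.
\end{abstract}

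\tableofcontents

\section{Introduction}

Let $\dot{x}=V(x)$ be a system of $N$ differential equations. Its
equilibria are the zeros of $V$, and we are interested in their number
when $N$ is large and the interactions between the variables are random.
May~\cite{May} observed that a linear system of this kind loses its
stability at a sharp threshold. For a nonlinear system one expects
exponentially many equilibria to appear beyond that threshold.

Fyodorov and Khoruzhenko~\cite{FK} confirmed this for the \emph{mean}
number of equilibria of an isotropic Gaussian model (see also~\cite{BFK}).
A mean, however, may be carried by very rare samples. The \emph{typical}
number was determined for isotropic fields on the sphere, by
Subag~\cite{Su} and Subag and Zeitouni~\cite{SZ} in the gradient case and
by Kivimae~\cite{Ki} in the non-gradient case. The two standard models
described below are not isotropic. For them, as far as we know, it has
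been open whether a typical sample has exponentially many equilibria.

\subsection{Neural networks and ecosystems}

The neural network of Sompolinsky, Crisanti and Sommers~\cite{SCS} is
\begin{equation}
\label{eq:scs}
\dot{x}_i=-x_i+\sum_{j=1}^{N}J_{ij}\tanh x_j,
\end{equation}
where the $J_{ij}$ are i.i.d.\ $N(0,g^2/N)$. Mean-field theory predicts
chaos for $g>1$. Wainrib and Touboul~\cite{WT} argued that at the same
value of $g$ the mean number of equilibria passes from one to
exponentially many. The growth rate of the mean was computed, by the
methods of theoretical physics, by Stubenrauch, Keup, Kurth, Helias and
van Meegen~\cite{SKKHM}.

The Lotka--Volterra system for the abundances $n_i\ge0$ of $N$ species is
\begin{equation}
\label{eq:lv}
\dot{n}_i=n_i\bigg(1-n_i-\sum_{j=1}^{N}\alpha_{ij}n_j\bigg),
\end{equation}
where the $\alpha_{ij}$ are i.i.d.\ $N(\mu/N,\sigma^2/N)$. An equilibrium
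is \emph{saturated}, or uninvadable, if no absent species has a positive
growth rate; equivalently, $n=(\one-\alpha n)_+$. Bunin's phase
diagram~\cite{Bu} contains a ``multiple attractors'' phase, in which
$\sigma>\sqrt2$. Using the replica method, Ros, Roy, Biroli, Bunin and
Turner~\cite{RRBBT} predicted that this phase has exponentially many
saturated equilibria. They also found that their typical number differs
from the mean. The rigorous results surveyed in~\cite{Survey} concern weak
interactions, for which the saturated equilibrium is unique.

\subsection{Random model}

We treat both systems at once. Fix $b\in\R$, $g>0$ and a Lipschitz
function $\phi:\R\to\R$. We assume that $\phi$ is $C^2$ outside a finite
set $S$, with bounded second derivative there. Let $J$ be an $N\times N$
matrix with i.i.d.\ $N(0,g^2/N)$ entries. An \emph{equilibrium} is a zero
of
\begin{equation*}
F(x)=x-b\one-J\phi(x),\qquad x\in\R^N,
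\end{equation*}
where $\phi(x)=(\phi(x_i))_{i\le N}$. If no coordinate of $x$ lies in $S$,
the Jacobian matrix of $F$ at $x$ is
\begin{equation*}
A(x)=I-JD(x),\qquad D(x)=\operatorname{diag}(\phi'(x_i)).
\end{equation*}

Mean-field theory treats the coordinates of an equilibrium as samples
from a law $N(b,\kappa)$ whose variance is self-consistent. With $Z$
standard Gaussian, put
\begin{equation*}
T(v)=g^2\,\E\,\phi(b+\sqrt{v}Z)^2,\qquad v>0.
\end{equation*}

\begin{definition}
A number $\kappa>0$ is an \emph{unstable mean-field solution} if, with
$X=b+\sqrt{\kappa}Z$,
\begin{equation*}
T(\kappa)=\kappa,\qquad T'(\kappa)\ne1,\qquad
\chi:=g^2\,\E\,\phi'(X)^2>1.
\end{equation*}
Its \emph{complexity} is
\begin{equation}
\label{eq:Sigma}
\Sigma=\frac12\max_{z\ge0}
\Big(\E\log\big(1+zg^2\phi'(X)^2\big)-z\Big).
\end{equation}
\end{definition}

The function being maximized vanishes at $z=0$ and has derivative
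$\chi-1$ there, so that $\Sigma>0$. We denote by $\nu$ the law of $X$, by
$\nu_x$ the empirical measure of the coordinates of $x$, and by $W_2$ the
quadratic Wasserstein distance. Let $\num(\delta)$ be the number of
equilibria with $W_2(\nu_x,\nu)\le\delta$.

\subsection{Leray measure}

The Leray measure of the zero set of a function $f$ is, formally,
$\int\delta(f(x))dx$. It was studied for random eigenfunctions on the
torus by Oravecz, Rudnick and Wigman~\cite{ORW}, and on the sphere by
Wigman~\cite{W}. Its moments involve no derivatives of $f$. The
expectation does not depend on the eigenvalue, and the second moment is a
multiple of $\int(1-u^2)^{-1/2}$, where $u$ is the two-point function. One
evaluates this integral by removing the \emph{singular set}, on which $u$
is close to $\pm1$, and bounding its contribution separately
\cite[sections 3.2 and 4.2]{W}.

We apply this method to the map $F$. By the law of large numbers we may
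choose $\delta_N\to0$ so that the set
\begin{equation*}
\typ=\big\{x\in\R^N:\ W_2(\nu_x,\nu)\le\delta_N,\
\dist(x_i,S)\ge N^{-2}\text{ for all }i\big\}
\end{equation*}
satisfies $\nu^{\otimes N}(\typ)\to1$. The Leray measure of the equilibria
in $\typ$ is
\begin{equation*}
\leray=\leray(J)=\sum_{x\in\typ:\ F(x)=0}\frac{1}{|\det A(x)|}.
\end{equation*}

\subsection{The expectation}

\begin{proposition}
\label{prop:exp}
Let $\kappa$ be an unstable mean-field solution. As $N\to\infty$,
\begin{equation*}
\E\leray\to\frac{1}{|1-T'(\kappa)|}.
\end{equation*}
\end{proposition}

We will see that the determinants in $\leray$ are typically of size
$e^{(\Sigma+o(1))N}$. Hence, if $\leray$ is not small, the sum has
exponentially many terms.

\subsection{Statement of the main results}

\begin{theorem}
\label{thm:main}
Let $\kappa$ be an unstable mean-field solution. For every $\epsilon>0$
and every sufficiently small $\delta>0$,
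\begin{equation*}
\PP\Big(e^{(\Sigma-\epsilon)N}\le\num(\delta)\le
e^{(\Sigma+\epsilon)N}\Big)\to1
\end{equation*}
as $N\to\infty$. Moreover, there is $c>0$ such that, with probability
tending to $1$, there are at least $e^{cN}$ equilibria whose mutual
distances exceed $c\sqrt{N}$.
\end{theorem}

\noindent For the neural network this gives a sharp transition.

\begin{theorem}
\label{thm:scs}
Consider the system \eqref{eq:scs}, and let $N\to\infty$.
\begin{enumerate}
\item If $g<1$, then with probability tending to $1$ the origin is the
only equilibrium.
\item If $g>1$, then the equation $\kappa=g^2\E\tanh^2(\sqrt{\kappa}Z)$
has a unique positive root, and it is an unstable mean-field solution for
$\phi=\tanh$, $b=0$. In particular, for every $\epsilon>0$, with
probability tending to $1$ there are at least $e^{(\Sigma-\epsilon)N}$
equilibria, where $\Sigma>0$ is given by \eqref{eq:Sigma}.
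\end{enumerate}
\end{theorem}

For the ecosystem, write
\begin{equation*}
m_0(\Delta)=\PP(\Delta+Z>0),\qquad
m_j(\Delta)=\E(\Delta+Z)_+^j\quad(j=1,2).
\end{equation*}
The function $m_2$ increases from $0$ to $1/2$ on $(-\infty,0]$. So for
$\sigma>\sqrt2$ there is a unique $\Delta<0$ with $\sigma^2m_2(\Delta)=1$.

\begin{theorem}
\label{thm:lv}
Let $\sigma>\sqrt2$ and $\mu>|\Delta|/m_1(\Delta)$. Then
$\chi=\sigma^2m_0(\Delta)>1$, and for every $\epsilon>0$, with probability
tending to $1$, the system \eqref{eq:lv} has at least
$e^{(\Sigma-\epsilon)N}$ saturated equilibria, where
\begin{equation*}
\Sigma=\frac{m_0(\Delta)}{2}\Big(\log\chi-1+\frac1\chi\Big)>0.
\end{equation*}
\end{theorem}

The curve $\mu=|\Delta|/m_1(\Delta)$ is the predicted boundary of the
phase of unbounded growth. Thus theorem \ref{thm:lv} covers the whole
multiple attractors phase of~\cite{Bu} for independent interactions.

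\begin{remark}
Theorem \ref{thm:main} gives the exact rate for the equilibria that follow
the mean-field law. For the total number it gives a lower bound only. The
computations of~\cite{SKKHM,RRBBT} indicate that equilibria with other
profiles are still more numerous, and we do not determine their rate. Nor
do we treat $g=1$ in \eqref{eq:scs}, or $\sigma\le\sqrt2$ in
\eqref{eq:lv}.
\end{remark}

\subsection{On the proofs of the main results}

The second moment of the \emph{number} of equilibria involves a product of
two random determinants. Without isotropy, it also leads to a variational
problem over the joint empirical laws of two points. The Leray measure
removes both difficulties. The determinants cancel, and the remaining
integral localizes at the fixed points of a map on $2\times2$ covariance
matrices. Outside the singular set this map has exactly one fixed point.
On the singular set the condition $\chi>1$ makes the contribution
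exponentially small, once we discard the badly conditioned equilibria.

There is one marked difference from~\cite{W}. Here the second moment is,
in general, larger than the square of the mean by a constant factor, so
that it gives only a positive probability. The usual remedy is to identify
the statistics responsible for the variance, as in~\cite{ALR,RW}. We take
another route. We compute $\E[\leray(J)\leray(\tilde{J})]$ for a pair of
matrices with correlation $\rho$, and find that its limit is analytic at
$\rho=1$. It follows that, along a random great circle of matrices,
$\leray$ is asymptotically an analytic function of the angle. Such a
function vanishes either identically or almost nowhere, while its values
at angles $\pi/2$ apart are independent. This forces a zero-one law
(proposition \ref{prop:01}), which is not specific to our model.

\subsection{Some conventions}

We write $A\ll B$ for $A=O(B)$. The implied constants and the small
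positive constants $c$ may depend on $\phi$, $b$, $g$, $\kappa$ and on
parameters such as $\epsilon$ and $\rho$, but not on $N$, which is always
large. The norm $|\cdot|$ is Euclidean, $\|\cdot\|$ is the operator norm,
and $s_{\min}$ is the least singular value. We use without comment that
$\|J\|\to2g$ in probability. For symmetric matrices, $C\le B$ means that
$B-C$ is positive semidefinite. We always put $y=x-b\one$ and
$\ty=\tx-b\one$.

Except in the proof of theorem \ref{thm:scs}(1), $\kappa$ is a fixed
unstable mean-field solution. We will use the formula
\begin{equation}
\label{eq:T'}
T'(\kappa)=\frac{g^2}{\kappa}\,\E\big[\phi(X)\phi'(X)(X-b)\big].
\end{equation}
We fix $\delta_0\in(0,\kappa/4)$ so that $\kappa$ is the only fixed point
of $T$ in $[\kappa-2\delta_0,\kappa+2\delta_0]$. It will be decreased once
more in section \ref{sec:sing}.

\subsection{Plan of the paper}

Section \ref{sec:exp} deals with first moments, and contains the proofs of
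proposition \ref{prop:exp} and of all the upper bounds. In section
\ref{sec:int} we express the second moment as an integral, and in section
\ref{sec:asymp} we evaluate it. Section \ref{sec:01} proves the zero-one
law and concludes the proofs of the theorems. Appendix \ref{sec:jac}
contains the estimates for the Jacobian matrix.

\section{Expectation}
\label{sec:exp}

\subsection{The Kac--Rice formula}

We use the following standard statement. It is Sard's theorem together
with the coarea formula for the two projections of the manifold
$\{\Phi=0\}$; see \cite[chapter 13]{BCSS} or \cite[chapter 6]{AW}.

\begin{lemma}
\label{lem:KR}
Let $G$ be a standard Gaussian vector in $\R^d$ and $U\subseteq\R^k$ an
open set. Let $\Phi:U\times\R^d\to\R^k$ be $C^1$ and affine in the second
variable. Assume that $\Phi(x,G)$ has a density for every $x$, and let
$p(x)$ be its value at $0$. Then almost surely all the zeros of
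$\Phi(\cdot,G)$ are nondegenerate, and for every Borel function
$\Psi\ge0$,
\begin{equation*}
\E\sum_{\Phi(x,G)=0}\Psi(x,G)=\int_U p(x)\,
\E\big[\Psi(x,G)\,|\det D_x\Phi(x,G)|\ \big|\ \Phi(x,G)=0\big]dx.
\end{equation*}
\end{lemma}

We apply it to $F$ on the set $U$ of points $x$ with $\phi(x)\ne0$ and
with no coordinate in $S$. Almost surely no equilibrium with
$\phi(x)\ne0$ has a coordinate in $S$. Indeed, if $\phi(x_j)\ne0$, the
equation $F(x)=0$ expresses the $j$th column of $J$ as a locally Lipschitz
function of $x$ and the other columns. So the exceptional matrices lie in
finitely many locally Lipschitz images of subsets of $\R^{N^2-1}$.

The coordinates of $J\phi(x)$ are i.i.d.\ centred Gaussians of variance
\begin{equation*}
K(x)=\frac{g^2}{N}|\phi(x)|^2.
\end{equation*}
Therefore the density of $F(x)$ at $0$ is
\begin{equation*}
p(x)=(2\pi K(x))^{-N/2}\exp\Big(-\frac{|y|^2}{2K(x)}\Big).
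\end{equation*}
We write $\PP_x$ and $\E_x$ for the law of $J$ conditioned upon $F(x)=0$.
With $e=\phi(x)/|\phi(x)|$ and $J_0$ an unconditioned copy of $J$, this is
the law of
\begin{equation}
\label{eq:cond}
J_0(I-ee^t)+\frac{y\,e^t}{|\phi(x)|}.
\end{equation}
Finally, put
\begin{equation*}
\win=\{x\in\R^N:\ |K(x)-\kappa|\le\delta_0\}.
\end{equation*}
If $W_2(\nu_x,\nu)\to0$, then $K(x)\to\kappa$ and $|y|^2/N\to\kappa$. In
particular $\typ\subseteq\win\cap U$.

\subsection{The regular equilibria}

Fix $0<\epsilon<\Sigma$.

\begin{definition}
An equilibrium $x\in\typ$ is \emph{regular} if
\begin{equation*}
\|J\|\le4g,\qquad s_{\min}(A(x))\ge N^{-4},\qquad
|\det A(x)|\ge e^{(\Sigma-\epsilon)N}.
\end{equation*}
We denote by $\leray^*$ the part of the sum $\leray$ that comes from the
regular equilibria.
\end{definition}

The next two lemmas are proved in appendix \ref{sec:jac}. For $x\in U$ and
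$z\ge0$ put
\begin{equation*}
f_x(z)=\frac1N\sum_{i=1}^{N}\log\big(1+zg^2\phi'(x_i)^2\big)-z,\qquad
f^*_x=\max_{z\ge0}f_x(z).
\end{equation*}

\begin{lemma}
\label{lem:det2}
For $x\in U$,
\begin{gather*}
e^{Nf^*_x}\le\E\det A(x)^2\ll Ne^{Nf^*_x},\\
\E_x\det A(x)^2\le\Big(1+\frac{|y|^2}{K(x)}\Big)\E\det A(x)^2.
\end{gather*}
Moreover, $f_x^*\to2\Sigma$ as $W_2(\nu_x,\nu)\to0$.
\end{lemma}

\begin{lemma}
\label{lem:reg}
Uniformly in $x\in\typ$, one has $\PP_x(x\text{ is regular})\to1$.
\end{lemma}

In particular, for $x\in\typ$ the polynomial $\det A(x)$ does not vanish
identically on the affine space $\{J:J\phi(x)=y\}$. Hence it is nonzero
almost everywhere on that space.

\begin{lemma}
\label{lem:sep}
A regular equilibrium is at distance at least $cN^{-4}$ from every other
equilibrium.
\end{lemma}

\begin{proof}
If $x$ is regular and $|v|<N^{-2}$, then no coordinate meets $S$ on the
segment from $x$ to $x+v$. By Taylor's formula,
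$F(x+v)=A(x)v+O(|v|^2)$. This does not vanish for $0<|v|<cN^{-4}$.
\end{proof}

\subsection{Leray measure}

Lemma \ref{lem:nonsing} below, whose proof is independent of this
subsection, gives in the case $\rho=0$
\begin{equation}
\label{eq:intp}
\lim_{N\to\infty}\int_{\typ}p(x)dx=\lim_{N\to\infty}\int_{\win}p(x)dx
=\frac{1}{|1-T'(\kappa)|}.
\end{equation}

\begin{proof}[Proof of proposition \ref{prop:exp}]
Lemma \ref{lem:KR} with $\Psi=1_{\typ}/|\det A|$ gives
$\E\leray=\int_{\typ}p$. It remains to use \eqref{eq:intp}.
\end{proof}

The same formula and lemma \ref{lem:reg} give
\begin{equation}
\label{eq:trunc}
\E(\leray-\leray^*)=\int_{\typ}p(x)\,
\PP_x(x\text{ is not regular})\,dx\to0.
\end{equation}

\subsection{The upper bounds}

\begin{proof}[Proof of the upper bound in theorem \ref{thm:main}]
Take $\delta$ so small that $W_2(\nu_x,\nu)\le\delta$ implies $x\in\win$,
$|y|^2\ll N$ and, for $x\in U$, $f_x^*\le2\Sigma+\epsilon$. Lemma
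\ref{lem:det2} and the Cauchy--Schwarz inequality then give
$\E_x|\det A(x)|\ll Ne^{(\Sigma+\epsilon/2)N}$. By lemma \ref{lem:KR} and
\eqref{eq:intp}, $\E\num(\delta)$ obeys the same bound. We conclude by
Markov's inequality.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:scs}(1)]
Here $\phi=\tanh$, $b=0$ and $g<1$. Each row of $I-J$ has a Gaussian
component of variance $g^2/N$ in a direction normal to the other rows. So,
with probability tending to $1$, every row is at distance at least
$N^{-3}$ from the span of the others. Then $s_{\min}(I-J)\ge N^{-4}$ by
\eqref{eq:negmom} below. We may also assume that $\|J\|\le4$.

An equilibrium $x\ne0$ satisfies $|x|\le4\sqrt{N}$. It also satisfies
$|x|\ge N^{-4}/4$, because $(I-J)x=J(\phi(x)-x)$ and
$|\phi(x)-x|\le|x|^2$. It remains to bound the expected number of
equilibria in this shell.

Since $|\phi'|\le1$, we have $f_x^*=0$. Put $t=|x|^2/(NK(x))$, so that
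$t\ge g^{-2}>1$. The inequalities of lemma \ref{lem:det2}, which do not
involve $\kappa$, give
\begin{align*}
p(x)\,\E_x|\det A(x)|
&\ll N\sqrt{t}\,e^{-\frac N2(t-1-\log t)}
\Big(\frac{2\pi e|x|^2}{N}\Big)^{-N/2}\\
&\ll e^{-cN}\Big(\frac{2\pi e|x|^2}{N}\Big)^{-N/2}.
\end{align*}
By Stirling's formula, the integral of the last factor over the shell is
$O(\sqrt{N}\log N)$. So the expected number tends to $0$, by lemma
\ref{lem:KR}.
\end{proof}

\section{An integral formula for the second moment}
\label{sec:int}

\subsection{The covariance matrix}

Let $0\le\rho\le1$, and put $\tilde{J}=\rho J+\sqrt{1-\rho^2}J'$, where
$J'$ is an independent copy of $J$. For fixed $x$ and $\tx$, the $N$ pairs
$\big((J\phi(x))_i,(\tilde{J}\phi(\tx))_i\big)$ are i.i.d.\ centred
Gaussian vectors, with covariance matrix
\begin{equation}
\label{eq:C}
C_\rho(x,\tx)=\frac{g^2}{N}\sum_{i=1}^{N}
\begin{pmatrix}
\phi(x_i)^2&\rho\,\phi(x_i)\phi(\tx_i)\\
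\rho\,\phi(x_i)\phi(\tx_i)&\phi(\tx_i)^2
\end{pmatrix}.
\end{equation}
Its determinant is $K(x)K(\tx)(1-\rho^2u^2)$, where the two-point function
$u=u(x,\tx)$ is the cosine of the angle between $\phi(x)$ and $\phi(\tx)$.

Let $\gamma_B$ be the density of $N(0,B)$ on $\R^2$. Where
$\det C_\rho>0$, define
\begin{equation*}
p_\rho(x,\tx)=\prod_{i=1}^{N}\gamma_{C_\rho(x,\tx)}(y_i,\ty_i).
\end{equation*}
This kernel contains the factor $(1-\rho^2u^2)^{-N/2}$, and it takes the
place of the kernel $(1-u^2)^{-1/2}$ of~\cite{W}. Note that
$p_0(x,\tx)=p(x)p(\tx)$.

\begin{proposition}
\label{prop:int}
For $0\le\rho<1$,
\begin{equation*}
\E\big[\leray(J)\leray(\tilde{J})\big]
=\iint_{\typ\times\typ}p_\rho(x,\tx)\,dx\,d\tx.
\end{equation*}
For $\rho=1$ and any Borel set $\mathcal{B}\subseteq\typ\times\typ$ on
which $\det C_1>0$,
\begin{equation*}
\E\sum_{\substack{(x,\tx)\in\mathcal{B}\\ F(x)=F(\tx)=0}}
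\frac{1}{|\det A(x)\det A(\tx)|}\le
\iint_{\mathcal{B}}p_1(x,\tx)\,dx\,d\tx.
\end{equation*}
\end{proposition}

\begin{proof}
Apply lemma \ref{lem:KR} to
$\Phi(x,\tx)=(y-J\phi(x),\ \ty-\tilde{J}\phi(\tx))$. Its density at $0$ is
$p_\rho$, and its Jacobian matrix is block diagonal. The determinants
cancel, and we obtain the integral of $p_\rho$ times the conditional
probability that both of them are nonzero. For $\rho<1$, the conditional
law of $(J,\tilde{J})$ has a density on the product of the two affine
spaces $\{J\phi(x)=y\}$ and $\{\tilde{J}\phi(\tx)=\ty\}$. So this
probability is $1$, by the remark after lemma \ref{lem:reg}.
\end{proof}

\subsection{The mean-field map for two points}

For a positive definite $2\times2$ matrix $B$, let $\PP_B$ be the law of
$(x,\tx)$ under which the pairs $(y_i,\ty_i)$ are i.i.d.\ $N(0,B)$. Put
\begin{equation*}
\TT_\rho(B)=\E_B\,C_\rho(x,\tx).
\end{equation*}
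This is a smooth function of $B$, and it does not depend on $N$.

Let $a_k$ be the coefficients of $g\phi(b+\sqrt{\kappa}Z)/\sqrt{\kappa}$
in the orthonormal Hermite polynomials of $Z$. Put
\begin{equation*}
H(q)=\sum_{k\ge0}a_k^2q^k,\qquad-1\le q\le1.
\end{equation*}
Then $H(1)=T(\kappa)/\kappa=1$ and $H'(1)=\sum ka_k^2=\chi$.

\begin{lemma}
\label{lem:fix}
For $0\le\rho\le1$ the equation $q=\rho H(q)$ has a unique solution
$q(\rho)$ in $(-1,1)$, and $\rho H'(q(\rho))<1$. The function
\begin{equation}
\label{eq:R}
R(\rho)=\frac{1}{(1-T'(\kappa))^2\,\big(1-\rho H'(q(\rho))\big)}
\end{equation}
extends analytically to an open interval containing $[0,1]$. Among the
positive definite matrices with diagonal entries in
$[\kappa-2\delta_0,\kappa+2\delta_0]$, the map $\TT_\rho$ has the single
fixed point
\begin{equation*}
C_*=C_*(\rho)=\kappa\begin{pmatrix}1&q(\rho)\\q(\rho)&1\end{pmatrix},
\end{equation*}
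and $\det(I-D\TT_\rho(C_*))=1/R(\rho)$.
\end{lemma}

\begin{proof}
Since $\chi>1$, we have $a_k\ne0$ for some $k\ge2$. Hence $H(q)>-|q|$ for
$0<|q|<1$, and there is no solution in $(-1,0)$.

The function $\rho H(q)-q$ is convex on $[0,1]$, nonnegative at $0$ and
nonpositive at $1$. It is negative just to the left of $1$; for $\rho=1$
this holds because $H'(1)>1$. So it has exactly one zero in $[0,1)$, and
its derivative there is negative. As $H$ is analytic in $(-1,1)$, the
implicit function theorem gives the extension of $q$, and therefore of
$R$.

The diagonal entries of $\TT_\rho(B)$ are $T(B_{11})$ and $T(B_{22})$.
When $B_{11}=B_{22}=\kappa$, the off-diagonal entry is
$\rho\kappa H(B_{12}/\kappa)$, by Mehler's formula. This identifies the
fixed point. It also shows that, in the coordinates
$(B_{11},B_{22},B_{12})$, the matrix $D\TT_\rho(C_*)$ is triangular, with
diagonal entries $T'(\kappa)$, $T'(\kappa)$ and $\rho H'(q(\rho))$.
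\end{proof}

\section{Asymptotics of the second moment}
\label{sec:asymp}

The goal of this section is the following.

\begin{proposition}
\label{prop:second}
For $0\le\rho<1$ one has $\E[\leray(J)\leray(\tilde{J})]\to R(\rho)$.
Moreover,
\begin{equation*}
\limsup_{N\to\infty}\E(\leray^*)^2\le R(1).
\end{equation*}
\end{proposition}

We divide the pairs $(x,\tx)$ according to the size of $\det C_\rho$. The
main term comes from the nonsingular set, where this determinant is
bounded below. A singular set is present only for $\rho=1$.

\subsection{The contribution of the nonsingular set}

\begin{lemma}
\label{lem:nonsing}
Let $0\le\rho\le1$ and $0<\delta_1<\det C_*(\rho)$. Let
$\mathcal{Y}_N\subseteq\win$ be Borel sets with
$\nu^{\otimes N}(\mathcal{Y}_N)\to1$, and put
\begin{equation*}
\mathcal{B}_N=\big\{(x,\tx)\in\mathcal{Y}_N\times\mathcal{Y}_N:\
\det C_\rho(x,\tx)\ge\delta_1\big\}.
\end{equation*}
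Then
\begin{equation*}
\iint_{\mathcal{B}_N}p_\rho(x,\tx)\,dx\,d\tx\to R(\rho).
\end{equation*}
\end{lemma}

For $\rho<1$ we have $\det C_\rho\ge(\kappa-\delta_0)^2(1-\rho^2)$ on
$\win\times\win$. So for small $\delta_1$ the set $\mathcal{B}_N$ is all
of $\mathcal{Y}_N\times\mathcal{Y}_N$. The case $\rho=0$ is
\eqref{eq:intp}.

\begin{proof}
Write $C=C_\rho(x,\tx)$ and $\TT=\TT_\rho$, and identify the symmetric
matrices with $\R^3$. Let $\omega$ be a continuous probability density
supported in the unit ball of $\R^3$. We insert the identity
\begin{equation*}
1=N^{3/2}\int\omega\big(\sqrt{N}(C-B)\big)dB
\end{equation*}
into the integral, and substitute $B=C_*+t/\sqrt{N}$. The integral becomes
\begin{equation}
\label{eq:local}
\int_{\R^3}\E_B\big[\omega(h)\,e^{\Lambda}\,1_{\mathcal{B}_N}\big]dt,
\end{equation}
where
\begin{equation*}
h=\sqrt{N}(C-B),\qquad
\Lambda=\sum_{i=1}^{N}\log\frac{\gamma_C(y_i,\ty_i)}{\gamma_B(y_i,\ty_i)}.
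\end{equation*}
Only the matrices $B$ in a fixed compact set contribute. This set consists
of positive definite matrices with diagonal entries in
$[\kappa-2\delta_0,\kappa+2\delta_0]$. By lemma \ref{lem:fix} and
compactness,
\begin{equation}
\label{eq:repel}
|\TT(B)-B|\ge c|B-C_*|
\end{equation}
on it.

Let $Q=\frac1N\sum_i(y_i,\ty_i)^t(y_i,\ty_i)$ and $\Xi=\sqrt{N}(Q-B)$.
Then
\begin{equation*}
\Lambda=-\frac N2\Big(\log\frac{\det C}{\det B}
+\tr\big((C^{-1}-B^{-1})Q\big)\Big).
\end{equation*}
For $|h|\le1$, Taylor's formula gives
\begin{equation}
\label{eq:Lambda}
\Lambda=\Lambda_B(h,\Xi)+O\Big(\frac{1+|\Xi|}{\sqrt{N}}\Big),
\end{equation}
where
\begin{equation*}
\Lambda_B(h,\Xi)=\tfrac12\tr\big(B^{-1}hB^{-1}\Xi\big)
-\tfrac14\tr\big((B^{-1}h)^2\big).
\end{equation*}

Under $\PP_B$, both $Q$ and $C$ are averages of $N$ i.i.d.\ matrices with
uniformly subexponential entries. Their means are $B$ and $\TT(B)$. Hence
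every fixed exponential moment of $|\Xi|$ is bounded for large $N$, and
\eqref{eq:Lambda} gives
\begin{equation}
\label{eq:UI}
\E_B\big[e^{2\Lambda}1_{|h|\le1}\big]\ll1.
\end{equation}
By \eqref{eq:repel}, the inequality $|h|\le1$ forces
$\sqrt{N}|C-\TT(B)|\ge c|t|-1$. Since $|t|\ll\sqrt{N}$, Bernstein's
inequality gives $\PP_B(|h|\le1)\ll e^{-c|t|^2}$. By the Cauchy--Schwarz
inequality, the integrand of \eqref{eq:local} is $O(e^{-c|t|^2})$. So we
may pass to the limit for each fixed $t$.

For fixed $t$, the central limit theorem shows that
$(\sqrt{N}(C-\TT(B)),\Xi)$ converges in law to a centred Gaussian pair
$(\xi,\Xi_\infty)$, whose law does not depend on $t$. Thus $h$ converges,
jointly with $\Xi$, to
\begin{equation*}
h_t=\xi+(D\TT(C_*)-I)t.
\end{equation*}
Next, $\PP_B(\mathcal{B}_N)\to1$. Indeed, $C\to C_*$ in probability.
Moreover, the laws of $x$ and $\tx$ have densities with respect to
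$\nu^{\otimes N}$ that are bounded in $L^2$, because
$B_{jj}=\kappa+O(N^{-1/2})$. By the uniform integrability \eqref{eq:UI},
the limit of \eqref{eq:local} is
\begin{equation*}
\E\int\omega(h_t)\,e^{\Lambda_{C_*}(h_t,\Xi_\infty)}dt
=R(\rho)\int\omega(h)\,\E\,e^{\Lambda_{C_*}(h,\Xi_\infty)}dh.
\end{equation*}
Here we changed the variable from $t$ to $h=h_t$, and used lemma
\ref{lem:fix} for the Jacobian.

For fixed $h$, the Gaussian variable
$\frac12\tr(C_*^{-1}hC_*^{-1}\Xi_\infty)$ has variance
$\frac12\tr((C_*^{-1}h)^2)$. So the last expectation equals $1$, and the
lemma follows.
\end{proof}

\subsection{The contribution of the singular set}
\label{sec:sing}

Now let $\rho=1$ and $C=C_1(x,\tx)$. The first lemma says that, when
$\chi>1$, the mean-field map pushes two nearly proportional points apart.

\begin{lemma}
\label{lem:expand}
If $\delta_0$ is small enough, then $\PP_B(C\le B)\le e^{-cN}$, uniformly
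over the positive definite $B$ with $|B_{11}-\kappa|\le2\delta_0$,
$|B_{22}-\kappa|\le2\delta_0$ and $\det B\le2\delta_0$.
\end{lemma}

\begin{proof}
Put $\lambda=B_{12}/B_{22}$ and $s^2=\det B/B_{22}$. Under $\PP_B$ we may
write $y_i=\lambda\ty_i+sZ_i$, with $Z_i$ standard Gaussian and
independent of $\ty_i$. Testing the inequality $C\le B$ on the vector
$(1,-\lambda)$ gives
\begin{equation}
\label{eq:V}
\frac1N\sum_{i=1}^{N}V_i^2\le1,\qquad
V_i=\frac{g}{s}\big(\phi(x_i)-\lambda\phi(\tx_i)\big).
\end{equation}
Choose $M$ so large that
\begin{equation*}
\theta:=\E\min\big(g^2\phi'(X)^2Z'^2,M\big)>1,
\end{equation*}
where $Z'$ is standard Gaussian and independent of $X$. This is possible
since $\chi>1$. We claim that $\E\min(V_1^2,M)\ge(1+\theta)/2$ for small
$\delta_0$. Hoeffding's inequality then shows that \eqref{eq:V} has
probability at most $e^{-cN}$.

To prove the claim, put $\zeta=b+\lambda\ty_1$. Then
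\begin{equation*}
V_1=r+g\,\frac{\phi(\zeta+sZ_1)-\phi(\zeta)}{s},
\end{equation*}
where $r$ is a function of $\ty_1$ alone. As $\delta_0\to0$ we have
$s\to0$, and the law $N(b,B_{11}-s^2)$ of $\zeta$ tends to $\nu$ in total
variation. The difference quotient is $O(|Z_1|)$, so by dominated
convergence it differs from $\phi'(\zeta)Z_1$ by $o(1)$ in $L^1$. The
function $\min(v^2,M)$ is Lipschitz in $v$, whence
\begin{align*}
\E\min(V_1^2,M)&=\E\min\big((r+g\phi'(\zeta)Z_1)^2,M\big)+o(1)\\
&\ge\E\min\big(g^2\phi'(\zeta)^2Z_1^2,M\big)+o(1)=\theta+o(1).
\end{align*}
For the inequality we conditioned upon $\ty_1$, and used that a shift
makes the modulus of a centred Gaussian stochastically larger.
\end{proof}

From now on $\delta_0$ is as in lemma \ref{lem:expand}, and
$\delta_0<\det C_*(1)$. We call a pair \emph{singular} if
$\det C<\delta_0$; this includes the pairs with $x=\tx$. Put
\begin{equation*}
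\mathcal{S}=\sum\frac{1}{|\det A(x)\det A(\tx)|},
\end{equation*}
where the sum runs over the singular ordered pairs of regular equilibria.

\begin{lemma}
\label{lem:sing}
One has $\E\mathcal{S}\ll e^{-cN}$.
\end{lemma}

\begin{proof}
Consider first the pairs with $N^{-10}\le\det C<\delta_0$. By proposition
\ref{prop:int}, it suffices to bound the integral of $p_1$ over such pairs
in $\win\times\win$.

The matrices $C$ that occur form a bounded set, and their least eigenvalue
is at least $cN^{-10}$. Divide this set into $O(N^{36})$ cells of diameter
at most $N^{-12}$. In a given cell choose a matrix $C_0$, and put
$B=(1+1/N)C_0$. Every $C$ in the cell satisfies $(1-1/N)C_0\le C\le B$.
Therefore
\begin{equation*}
\gamma_C\le\Big(\frac{\det B}{\det C}\Big)^{1/2}\gamma_B
\le\frac{N+1}{N-1}\,\gamma_B.
\end{equation*}
So the cell contributes $O(\PP_B(C\le B))$, which is $O(e^{-cN})$ by lemma
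\ref{lem:expand}. Summing over the cells only changes $c$.

It remains to treat the pairs with $\det C<N^{-10}$, for which we do not
use the integral formula. Fix a regular equilibrium $x$. We have
\begin{equation}
\label{eq:detC}
\det C=K(x)\,\frac{g^2}{N}\dist\big(\phi(\tx),\R\phi(x)\big)^2.
\end{equation}
Thus $\phi(\tx)=\lambda\phi(x)+v$, with $|\lambda|\ll1$ and
$|v|\ll N^{-9/2}$. Applying $J$, we find that $\ty=\lambda y+Jv$. Hence
$\ty$ lies within $O(N^{-9/2})$ of a fixed segment of length
$O(\sqrt{N})$.

By lemma \ref{lem:sep}, there are only $O(N^{9/2})$ regular equilibria
$\tx$ with this property. Each has weight at most
$e^{-(\Sigma-\epsilon)N}$. So these pairs contribute
$O(N^{9/2}e^{-(\Sigma-\epsilon)N}\leray^*)$ to $\mathcal{S}$. Since
$\E\leray^*\ll1$, the lemma follows.
\end{proof}

\begin{proof}[Concluding the proof of proposition \ref{prop:second}]
For $\rho<1$, combine proposition \ref{prop:int} with lemma
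\ref{lem:nonsing}. For the second statement, $(\leray^*)^2$ is the sum of
$\mathcal{S}$ and the contribution of the pairs with $\det C\ge\delta_0$.
The expectation of the latter is at most $R(1)+o(1)$, by proposition
\ref{prop:int} and lemma \ref{lem:nonsing} with $\delta_1=\delta_0$. The
expectation of the former tends to $0$ by lemma \ref{lem:sing}.
\end{proof}

\section{From the second moment to high probability}
\label{sec:01}

\subsection{A zero-one law}

Let $G$ and $G'$ be independent standard Gaussian vectors, whose dimension
may depend on $N$. Put $G_\rho=\rho G+\sqrt{1-\rho^2}G'$.

\begin{proposition}
\label{prop:01}
Let $0\le L_N^*\le L_N$ be integrable functions of $G$. Let $R$ be real
analytic on an open interval containing $[0,1]$, with $R(0)>0$. Assume
that
\begin{enumerate}
\item $\E(L_N-L_N^*)\to0$;
\item $\E[L_N(G)L_N(G_\rho)]\to R(\rho)$ for every $0\le\rho<1$;
\item $\limsup\E(L_N^*)^2\le R(1)$.
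\end{enumerate}
Then $\PP(L_N^*\le\eta_N)\to0$ for every sequence $\eta_N\to0$.
\end{proposition}

\begin{proof}
\emph{The chaos expansion.}
Let $P_sf(G)=\E[f(G_s)\,|\,G]$ be the Ornstein--Uhlenbeck operator. For
$f\ge0$ one has $\|P_sf\|_2^2=\E[f(G)f(G_{s^2})]$. By (2), $P_sL_N$ is
bounded in $L^2$ for every $s<1$. Nelson's hypercontractive inequality
\cite[chapter 5]{Ja} states that $\|P_sf\|_{1+s^{-2}}\le\|f\|_2$. Writing
$P_s=P_{s/s'}P_{s'}$ with $s<s'<1$, we see that $P_sL_N$ is bounded in
$L^p$ for some $p=p(s)>2$.

The function $P_s(L_N-L_N^*)$ lies between $0$ and $P_sL_N$, and tends to
$0$ in $L^1$ by (1). So it tends to $0$ in $L^2$. Hence (2) also holds for
$L_N^*$.

Let $w_{N,k}$ be the squared norm of the projection of $L_N^*$ onto the
Hermite polynomials of degree $k$. We have shown that
\begin{equation*}
\sum_{k\ge0}w_{N,k}\,\rho^k\to R(\rho),\qquad0\le\rho<1.
\end{equation*}
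By (3) these power series are uniformly bounded in the unit disc. By
Vitali's theorem, $w_{N,k}\to w_k$ for each $k$, where
$\sum w_k\rho^k=R(\rho)$ on $[0,1)$. By monotone convergence,
$\sum w_k=R(1)$. So (3) implies that $(w_{N,k})_k\to(w_k)_k$ in $\ell^1$.

By Pringsheim's theorem, a power series with nonnegative coefficients is
singular at its radius of convergence. Since $R$ is analytic at $1$, that
radius exceeds $1$. Thus, for some $r>1$,
\begin{equation}
\label{eq:decay}
\sum_{k\ge m}w_k\ll r^{-m}.
\end{equation}

\emph{Restriction to a great circle.}
For $\vartheta\in\mathbb{T}=\R/2\pi\mathbb{Z}$ put
\begin{equation*}
Y_N(\vartheta)=L_N^*(G\cos\vartheta+G'\sin\vartheta).
\end{equation*}
This process is stationary, and
\begin{equation*}
\E[Y_N(0)Y_N(\vartheta)]=\sum_kw_{N,k}\cos^k\vartheta.
\end{equation*}
The Fourier coefficients of $\cos^k\vartheta$ are nonnegative, have sum
$1$, and vanish at frequencies $|j|>k$. Therefore
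\begin{equation*}
\sum_{|j|\ge m}\E|\widehat{Y}_N(j)|^2\le\sum_{k\ge m}w_{N,k}.
\end{equation*}
It follows that the laws of $Y_N$ are tight in $L^2(\mathbb{T})$. Let $Y$
be the limit in law along a subsequence. By Fatou's lemma and
\eqref{eq:decay}, $\E|\widehat{Y}(j)|^2\ll r^{-|j|}$. Hence $Y$ is almost
surely a real analytic function.

\emph{Independence.}
Let $\Theta$ be uniform on $\mathbb{T}$ and independent of everything
else. Along the subsequence, the pair
$(Y_N(\Theta),Y_N(\Theta+\pi/2))$ converges in law to
$(Y(\Theta),Y(\Theta+\pi/2))$. The former consists of two independent
copies of $L_N^*$. So the entries of the latter are independent, and each
has the limit law of $L_N^*$.

Let $\pi_0=\PP(Y(\Theta)=0)$. An analytic function on $\mathbb{T}$ either
vanishes identically or has finitely many zeros. Therefore
\begin{equation*}
\pi_0=\PP(Y\equiv0)
=\PP\big(Y(\Theta)=Y(\Theta+\pi/2)=0\big)=\pi_0^2.
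\end{equation*}
Since $L_N^*$ is bounded in $L^2$, we have
$\E Y(\Theta)=\lim\E L_N^*=\sqrt{R(0)}>0$. So $\pi_0\ne1$, and hence
$\pi_0=0$. Thus every subsequence has a further subsequence along which
$L_N^*$ converges to a law with no atom at $0$. This proves the
proposition.
\end{proof}

\subsection{Concluding the proofs of the main results}

\begin{proof}[Proof of theorem \ref{thm:main}]
The upper bound was proved in section \ref{sec:exp}. Regard $\leray$ and
$\leray^*$ as functions of the standard Gaussian vector $\sqrt{N}J/g$.
They satisfy the assumptions of proposition \ref{prop:01}, by
\eqref{eq:trunc}, lemma \ref{lem:fix} and proposition \ref{prop:second}.
So $\leray^*\ge1/N$ with probability tending to $1$.

Each term of $\leray^*$ is at most $e^{-(\Sigma-\epsilon)N}$. Hence, for
any fixed $\delta>0$ and large $N$,
\begin{equation*}
\num(\delta)\ge N^{-1}e^{(\Sigma-\epsilon)N}
\end{equation*}
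on this event. Since $\epsilon$ is arbitrary, the lower bound follows.

For the last assertion, join two distinct regular equilibria by an edge if
they form a singular pair. By the Motzkin--Straus inequality~\cite{MS},
with the weights $1/|\det A(x)|$, this finite graph has an independent set
of size at least $(\leray^*)^2/\mathcal{S}$. By lemma \ref{lem:sing} and
Markov's inequality, this ratio exceeds $e^{cN}$ with probability tending
to $1$. By \eqref{eq:detC}, a nonsingular pair satisfies
$|x-\tx|\gg|\phi(x)-\phi(\tx)|\gg\sqrt{N}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:scs}(2)]
As $\tanh(t)/t$ is decreasing for $t>0$, the ratio $T(v)/v$ decreases
strictly from $g^2$ to $0$. So $T$ has a unique positive fixed point
$\kappa$. Since $t\tanh'(t)<\tanh t$ for $t>0$, formula \eqref{eq:T'}
gives $T'(\kappa)<1$. Finally, $\tanh$ is odd and not linear. Thus $a_0=0$
and $a_k\ne0$ for some $k\ge3$, whence $\chi=\sum ka_k^2>\sum a_k^2=1$.
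Now apply theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:lv}]
Write $\alpha=\frac{\mu}{N}\one\one^t-J$, so that $J$ is as above with
$g=\sigma$. Take $\phi(t)=t_+$, $b=-1$ and $\kappa=\Delta^{-2}$. Then
$X=\sqrt{\kappa}(\Delta+Z)$, and
$T(\kappa)=\sigma^2\kappa\,m_2(\Delta)=\kappa$.

Gaussian integration by parts gives $\E[(\Delta+Z)_+Z]=m_0(\Delta)$. By
\eqref{eq:T'}, it follows that $T'(\kappa)=\sigma^2m_0(\Delta)=\chi$. It
also follows that $m_2=m_0+\Delta m_1<m_0$, so that $\chi>1$. Thus
$\kappa$ is an unstable mean-field solution. In \eqref{eq:Sigma} we
maximize $m_0(\Delta)\log(1+z\sigma^2)-z$. The maximum is at
$1+z\sigma^2=\chi$, which gives the stated value of $\Sigma$.

Let $\langle\cdot\rangle$ denote the average of the coordinates of a
vector. We have $\mu\E X_+=\mu m_1(\Delta)/|\Delta|>1$. So, for small
$\delta$, every $x$ counted by $\num(\delta)$ satisfies
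$\mu\langle x_+\rangle>1$. For such $x$ put
\begin{equation*}
t=\frac{1}{\mu\langle x_+\rangle-1}>0,\qquad n=t\,x_+.
\end{equation*}
Then $1-\mu\langle n\rangle=-t$, and therefore
\begin{equation*}
\one-\alpha n=t(-\one+Jx_+)=tx.
\end{equation*}
Hence $n=(\one-\alpha n)_+$ is a saturated equilibrium. The last two
identities recover $t$ and $x$ from $n$, so the map $x\mapsto n$ is
injective. The result follows from theorem \ref{thm:main}.
\end{proof}

\appendix

\section{The irregular equilibria are rare}
\label{sec:jac}

Here we prove lemmas \ref{lem:det2} and \ref{lem:reg}. We write $A=A(x)$,
$D=D(x)$, $d_i=\phi'(x_i)$ and $\phi_i=\phi(x_i)$. We denote the $i$th row
of $J$ by $J_i$.

\subsection{The second moment of the determinant}

\begin{proof}[Proof of lemma \ref{lem:det2}]
Expand $\det(I-JD)$ in the principal minors of $J$. Distinct minors are
orthogonal in $L^2$, and a minor of size $k$ has second moment
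$k!(g^2/N)^k$. Since $k!/N^k=\int_0^\infty Nz^ke^{-Nz}dz$, we obtain
\begin{equation*}
\E\det A^2=\int_0^\infty Ne^{-Nz}\prod_{i=1}^{N}(1+zg^2d_i^2)\,dz
=\int_0^\infty Ne^{Nf_x(z)}dz.
\end{equation*}
The product is increasing in $z$. Integrating over $z\ge z_0$ only, we get
the lower bound $e^{Nf_x(z_0)}$, for any $z_0\ge0$. For the upper bound,
use that $f_x^*\ge0$ and $\int_0^\infty e^{f_x}dz\ll1$.

Next, write $J=J(I-ee^t)+\xi e^t$, with $e$ as in \eqref{eq:cond}. The
vector $\xi=Je$ has law $N(0,\frac{g^2}{N}I)$ and is independent of the
first summand. A determinant is affine under perturbations of rank one, so
that $\det A=\beta_0+\langle\beta,\xi\rangle$, where $\beta_0$ and $\beta$
depend on the first summand only. Thus
\begin{equation*}
\E\det A^2=\E\Big[\beta_0^2+\frac{g^2}{N}|\beta|^2\Big].
\end{equation*}
The conditioning sets $\xi=y/|\phi(x)|$, so that
$N|\xi|^2/g^2=|y|^2/K(x)$. The bound for $\E_x\det A^2$ now follows from
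the Cauchy--Schwarz inequality.

Finally, $f_x'(z)\le1/z-1$, so the maximum is attained in $[0,1]$. On this
interval the functions $f_x$ are uniformly Lipschitz. They converge
pointwise as $\nu_x\to\nu$, because $\phi'$ is bounded and continuous
outside $S$. Hence $f_x^*\to2\Sigma$.
\end{proof}

\subsection{Proof of lemma \ref{lem:reg}}

We bound the singular values through distances between rows, following
Tao and Vu~\cite{TV}. We compare the determinant with its second moment by
regularization and concentration, following Ben Arous, Bourgade and
McKenna~\cite{BBM}. For a matrix of full row rank one has
\cite[lemma A.4]{TV}
\begin{equation}
\label{eq:negmom}
\sum_js_j^{-2}=\sum_i\ell_i^{-2},
\end{equation}
where the $s_j$ are the singular values and $\ell_i$ is the distance from
the $i$th row to the span of the other rows.

Let $x\in\typ$; all the estimates below are uniform in $x$. We realize
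$\PP_x$ by \eqref{eq:cond}, and put $A_0=I-J_0D$. Since
$|y|/|\phi(x)|\to g$, both $\|J_0\|$ and $\|J\|$ are at most $4g$ with
probability tending to $1$.

By \eqref{eq:T'} and $T'(\kappa)\ne1$, the variable
$\phi'(X)(X-b)-\phi(X)$ is not almost surely zero. Neither is $\phi'(X)$,
since $\chi>1$. As $\nu_x\to\nu$, there is $\tau>0$ such that each of the
inequalities
\begin{equation}
\label{eq:tau}
|d_jy_j-\phi_j|\ge\tau,\qquad|d_j|\ge\tau
\end{equation}
holds for at least $\tau N$ indices $j$.

\subsubsection{The least singular value}

Under $\PP_x$ the rows of $J$ are independent. Fix $i$, and condition upon
the other rows, assuming that they form a matrix of norm at most $4g$. Let
$v$ be a unit vector orthogonal to the other rows of $A$. Write
\begin{equation*}
Dv=\lambda\phi(x)+v',\qquad v'\perp\phi(x).
\end{equation*}
Then $\ell_i\ge|(Av)_i|$, and
\begin{equation*}
(Av)_i=v_i-\lambda y_i-\langle J_i,v'\rangle
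\end{equation*}
is Gaussian, with mean $v_i-\lambda y_i$ and standard deviation
$g|v'|/\sqrt{N}$.

For $j\ne i$ we have $v_j=\lambda y_j+\langle J_j,v'\rangle$ and
$d_jv_j=\lambda\phi_j+v'_j$. Hence
\begin{equation*}
\lambda(d_jy_j-\phi_j)=v_j'-d_j\langle J_j,v'\rangle.
\end{equation*}
By \eqref{eq:tau} this gives $|\lambda|\ll|v'|$. Consequently
\begin{equation*}
|\lambda y_i|+\Big(\sum_{j\ne i}v_j^2\Big)^{1/2}\ll\sqrt{N}|v'|.
\end{equation*}

So either $|v'|\ge c/\sqrt{N}$, and the standard deviation is at least
$c/N$, or the mean is at least $1/2$ in modulus. In both cases the
conditional probability that $\ell_i\le N^{-3}$ is $O(N^{-2})$. A union
bound over $i$ and \eqref{eq:negmom} give
\begin{equation}
\label{eq:smin}
\PP_x\big(s_{\min}(A)\ge N^{-4}\big)\to1.
\end{equation}

\subsubsection{The number of small singular values}

Choose a set $\mathcal{I}$ of $k=\lceil N^{3/4}\rceil$ indices with
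$|d_j|\ge\tau$. Let $A'$ be the matrix $A_0$ with these rows deleted. Fix
$i\notin\mathcal{I}$, and condition upon the other rows of $J_0$, assuming
again that they form a matrix of norm at most $4g$. The space
\begin{equation*}
\mathcal{V}=\big\{v:\ v_i=0,\ (A_0v)_j=0\text{ for all }
j\notin\mathcal{I}\cup\{i\}\big\}
\end{equation*}
has dimension at least $k$, and it is orthogonal to the other rows of
$A'$.

For $v\in\mathcal{V}$ we have $v_j=(J_0Dv)_j$ outside
$\mathcal{I}\cup\{i\}$, and $|v_j|\le|(Dv)_j|/\tau$ on $\mathcal{I}$.
Therefore $|v|^2\le(16g^2+\tau^{-2})|Dv|^2$. So the projection of the
$i$th row of $A_0$ onto $\mathcal{V}$ is a centred Gaussian vector with
covariance at least $(c/N)I$. It follows that, for the matrix $A'$, the
conditional expectation of $\ell_i^{-2}$ is $O(N/k)$.

By \eqref{eq:negmom}, the expected number of singular values of $A'$ below
$N^{-1/4}$, on the event $\|J_0\|\le4g$, is
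\begin{equation*}
\ll N^{-1/2}\cdot\frac{N^2}{k}\ll N^{3/4}.
\end{equation*}
By interlacing, restoring the $k$ rows adds at most $k$ such singular
values. Passing from $A_0$ to its rank one perturbation $A$ adds at most
one more. Thus, with probability tending to $1$,
\begin{equation}
\label{eq:count}
\#\{j:\ s_j(A)\le N^{-1/4}\}\le N^{4/5}.
\end{equation}

\subsubsection{The determinant}

Put $\eta=N^{-1/3}$ and
\begin{equation*}
\Gamma(A)=\sum_j\log\big(s_j(A)^2+\eta^2\big).
\end{equation*}
The function $\log(s^2+\eta^2)$ is $\eta^{-1}$-Lipschitz in $s$. By the
Hoffman--Wielandt inequality for singular values, $\Gamma(A_0)$ is an
$O(\eta^{-1})$-Lipschitz function of the standard Gaussian vector
$\sqrt{N}J_0/g$. Gaussian concentration~\cite{Le} therefore gives
\begin{equation*}
\operatorname{Var}\Gamma(A_0)\ll\eta^{-2},\qquad
\log\E e^{\Gamma(A_0)}\le\E\Gamma(A_0)+O(\eta^{-2}).
\end{equation*}
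Since $e^{\Gamma(A_0)}\ge\det A_0^2$, lemma \ref{lem:det2} shows that
\begin{equation*}
\Gamma(A_0)\ge(2\Sigma-o(1))N
\end{equation*}
with probability tending to $1$.

The counting functions of the singular values of $A$ and $A_0$ differ by
at most $1$. So $\Gamma(A)=\Gamma(A_0)+O(\log N)$ when both matrices have
bounded norm. Finally, on the events in \eqref{eq:smin} and
\eqref{eq:count},
\begin{equation*}
\Gamma(A)-\log\det A^2=\sum_j\log\Big(1+\frac{\eta^2}{s_j(A)^2}\Big)
\ll N^{4/5}\log N+N^{3/2}\eta^2=o(N).
\end{equation*}
Hence $|\det A|\ge e^{(\Sigma-\epsilon)N}$ with probability tending to
$1$. Together with \eqref{eq:smin} and the bound on $\|J\|$, this proves
lemma \ref{lem:reg}. \qed

\end{document}
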